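\documentclass[oneside,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title[Siegel's formula uniformly in the number of variables]{Siegel's formula uniformly in the number of variables and its application to Tartakowsky's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{11E20, 11E25, 11E45, 11F27, 11F30, 11P55}
\keywords{Siegel's formula; theta functions; Eisenstein series; cusp forms; local--global principle; smoothing parameter.}

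\begin{abstract}
Let $\F$ be a positive definite integral quadratic form in $n$ variables with determinant $D$. Siegel's formula gives the Eisenstein part of its theta series. We determine, uniformly in $n$ and up to a power of $3D^{1/n}$, where this part begins to govern the representation numbers. Under a mild condition on the discriminant group, every $m\geq n(3D^{1/n})^{100}$ has at least as many representations as Siegel's formula predicts, up to an exponentially small relative error, and the excess is an explicit sum of positive terms. We deduce that every form in $n\geq10$ variables represents all locally represented $m\geq C(n+D)$, with $C$ absolute. For every form in $n\geq 8$ variables, Siegel's formula is a good approximation once $m$ is large compared with $n$ times the squared smoothing parameter, and we prove a converse. For bounded level this gives the range $m\geq Cn\log n$, which is best possible.
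\end{abstract}

\maketitle

\section{Introduction and notation}\label{sec_intro}

We write $e(x)=e^{2\pi ix}$, reserve $p$ for primes, and denote by $[m]f$ the $m$th Fourier coefficient of a modular form $f$. \emph{All implied constants are absolute unless a dependence is indicated.}

Let $\F(x_1,\ldots,x_n)$, $n\geq5$, be a positive definite quadratic form with integer coefficients, and let $B$ be its Hessian matrix. Put
\[
k=n/2,\qquad D=\det B,\qquad \Delta=D^{1/n}.
\]
Let $L$ be the lattice $\zz^n$ with the inner product $\ip{x}{y}=xBy^T$, so that $|x|^2=2\F(x)$, and let $L^*$ be its dual. The level $N$ is the least positive integer with $N|\xi|^2\in2\zz$ for all $\xi\in L^*$. The elementary divisors of $B$ are $d_1\mid d_2\mid\cdots\mid d_n$. We call $\F$ even unimodular if $D=1$. A positive integer is locally represented if it is a value of $\F$ over every $\zz_p$.

The theta series $\theta_\F(z)=\sum_{x\in L}e(\F(x)z)$ splits as
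\[
\theta_\F(z)=E_\F(z)+S_\F(z),
\]
where $S_\F$ is a cusp form and the Eisenstein series $E_\F$ is the weighted average of the theta series in the genus. For $m\geq 1$, Siegel's formula \cite{siegel} reads
\begin{equation}\label{siegel}
[m]E_\F=M(m)\,\Sing(m),\qquad M(m)=\frac{(2\pi)^km^{k-1}}{\Gamma(k)\sqrt D},\qquad \Sing(m)=\prod_p\beta_p(m),
\end{equation}
where $\beta_p(m)=\lim_{j\to\infty}p^j\operatorname{vol}\{x\in\zz_p^n:\F(x)\equiv m\bmod p^j\}$. For even $n$, Aygin \cite{aygin} expressed $E_\F$ through divisor functions, using the constant terms of $\theta_\F$ at the cusps. He evaluated it for several families with an arbitrary number of variables.

Such formulas describe the representation numbers $[m]\theta_\F$ only for those $m$ at which $S_\F$ is under control. For fixed $n$ this is a classical subject. Tartakowsky \cite{tart} showed that every large locally represented integer is represented. Watson \cite{watson} (see also \cite[Section 1]{BD}) proved that the exceptions satisfy
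\begin{equation}\label{wat}
m\ll_n D^{5/(n-4)+1/n}\quad(5\leq n\leq9),\qquad m\ll_nD\quad(n\geq10).
\end{equation}
Further effective results are in \cite{BD,HI,KMVY,waibel}.

Much less is known when $n$ grows. For the sum of $n$ squares, Mirek, Szarek and Wr\'obel \cite{MSW} obtained an asymptotic formula for $m\geq Cn^3$. The range $m\geq Cn^2$ is available under arithmetic conditions, see the discussion in \cite{NW}, and $m\ll n$ is studied in \cite{HR,NW}. Sardari \cite{sardari} studied random even unimodular forms in growing dimension.

In this paper we treat arbitrary forms and obtain the correct dependence on $n$. We use the normalized Bessel function
\[
\J_k(X)=\Gamma(k)(kX)^{-(k-1)/2}J_{k-1}\bigl(2\sqrt{kX}\bigr)=\sum_{j\geq0}\frac{\Gamma(k)(-kX)^j}{j!\,\Gamma(k+j)}.
\]
Given $m$, we put
\begin{equation}\label{Pdef}
X_\xi=\frac{4\pi^2m}{n}|\xi|^2,\qquad P_\F(m)=\sum_{\substack{\xi\in L^*\\ X_\xi\leq k/10}}\J_k(X_\xi).
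\end{equation}

\begin{theorem}[Main Theorem]\label{mainth}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, and suppose that $B$ has rank at least $n/5$ modulo every prime. Then for every $m\geq n(3\Delta)^{100}$ we have $[m]E_\F>0$ and
\[
[m]\theta_\F=(1+\varepsilon)\,P_\F(m)\,[m]E_\F,\qquad |\varepsilon|\leq e^{-n/200}.
\]
Each term of $P_\F(m)$ lies between $e^{-X_\xi-X_\xi^2/k}$ and $e^{-X_\xi}$. In particular $P_\F(m)\geq1$, and
\[
[m]\theta_\F\geq(1-e^{-n/200})\,[m]E_\F.
\]
\end{theorem}

\begin{remark}
The rank condition says that $L^*/L$ can be generated by at most $4n/5$ elements. It holds unless $D$ is divisible by some $p^j$ with $j>4n/5$. Nothing is assumed about the shape of $L$: the theorem applies even when $m$ is exponentially smaller than the level and the last successive minimum.
\end{remark}

Thus, from a point linear in $n$ onwards, no class falls appreciably below the average of its genus. A class may lie far above it, and $P_\F(m)$ measures by how much. From Theorem \ref{mainth} we derive a local--global principle with no rank condition.

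\begin{theorem}\label{tartth}
There are absolute constants $A$ and $C$ such that $\F$ represents a locally represented integer $m$ in each of the following cases.
\begin{enumerate}
\item[(a)] $n\geq10$ and $m\geq C(n+D)$.
\item[(b)] $n\geq5$ and $m\geq(3\Delta)^A(n+\mu)$, where $\mu$ is the largest of the coefficients of $x_1^2,\ldots,x_n^2$ in $\F$.
\end{enumerate}
\end{theorem}

Part (a) is Watson's linear bound with an absolute constant. The linear growth in $n$, in $D$ and in $\mu$ is needed, see Remark \ref{sharp}.

Our last theorem locates the point where \eqref{siegel} becomes a good approximation. For $s>0$ let
\[
\Phi(s)=\sum_{\xi\in L^*}e^{-\pi s|\xi|^2},\qquad H(s)=\Phi(s)-1,
\]
and define $\eta=\eta(\F)$ by $H(\eta)=1/2$. Then $\sqrt\eta$ is the smoothing parameter of Micciancio and Regev \cite{MR}.

\begin{theorem}\label{asyth}
\begin{enumerate}
\item[(a)] Let $n\geq8$ and $s\geq\eta$. If $m$ is locally represented and $T=m/(ns)\geq(3\Delta)^{500}$, then
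\[
\bigl|[m]S_\F\bigr|\leq\Bigl(H(s)^{\sqrt T}+T^{-n/64}\Bigr)\,[m]E_\F.
\]
\item[(b)] Let $n\geq24$ and $\eta\geq(3\Delta)^{100}$. Then $[m]S_\F>\frac14[m]E_\F$ for some $m\geq n\eta/30$.
\end{enumerate}
\end{theorem}

So for each individual form the threshold is $n\eta$, up to a fixed power of $3\Delta$. For forms of bounded level this gives the range $m\geq Cn\log n$, which cannot be improved for sums of squares. We have made no effort to optimize the numerical constants and exponents.

The proofs use the expansions of $\theta_\F$ at the cusps, as in the circle method \cite[Chapter 11]{iwaniec}. When $m$ is comparable to $n$, the non-constant terms of these expansions can exceed the constant terms by a factor exponential in $n$, so they cannot be treated as errors. Instead we measure all errors against $\Phi(4\pi m/n)$, whose size we never need to know. A convexity inequality shows that $\Phi$ varies slowly at this point, and this forces the cusp $0$ to dominate. At that cusp the significant frequencies lie before the first zero of the Bessel function, so they all contribute with the same sign.

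Section \ref{sec_app} contains applications, including one to a level $2$ family from \cite{aygin}. In Sections \ref{sec_gauss} and \ref{sec_cusp} we prepare the estimates, and in Sections \ref{sec_main}--\ref{sec_asy} we prove the three theorems.

\section{Applications to forms of bounded level}\label{sec_app}

We use the following bound, proved in Lemma \ref{count}:
\begin{equation}\label{Hbound}
H(s)\leq\sum_{j\geq1}\bigl((n+1)^4e^{-2\pi s/N}\bigr)^j.
\end{equation}

\begin{corollary}\label{corlevel}
Let $n\geq8$. If $m\geq(3\Delta)^{500}Nn\log(2n+2)$ is locally represented, then $|[m]S_\F|\leq\frac2n[m]E_\F$.
\end{corollary}

\begin{proof}
For $s=N\log(2n+2)$, \eqref{Hbound} gives $H(s)\leq1/n$. Apply Theorem \ref{asyth}(a).
\end{proof}

Since $\Delta\leq N$, the range is $m\gg_Nn\log n$. For $\F=x_1^2+\cdots+x_n^2$ we have $\Delta=2$ and $\Phi(s)=(\sum_{j\in\zz}e^{-\pi sj^2/2})^n$, so $\eta\sim\frac2\pi\log n$. Hence the order $n\log n$ is sharp by Theorem \ref{asyth}(b).

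Theorem \ref{mainth} describes the transition itself. The level $2$ forms in \cite[Section 2]{aygin} are the orthogonal sums of copies of the root lattice $D_4$. For $8\mid n$, let $D_n^+$ be the even unimodular lattice generated by $D_n$ and $(\frac12,\ldots,\frac12)$.

\begin{corollary}\label{corcut}
Let $n\to\infty$.
\begin{enumerate}
\item[(a)] If $m=\frac{n}{4\pi^2}(\log n+w+o(1))$ with $w$ fixed, then
\[
\frac{[m]\theta_\F}{[m]E_\F}\longrightarrow
\begin{cases}
\exp(6e^{-w})&\text{if }L=D_4\perp\cdots\perp D_4,\\
\cosh(2e^{-w})&\text{if }L=D_n^+.
\end{cases}
\]
\item[(b)] If $2\pi^2m/n-\log n\to\infty$, then $[m]\theta_\F\sim[m]E_\F$ uniformly over all even unimodular $\F$.
\item[(c)] If $\F$ is even unimodular and represents $1$, then for large $n$ we have $[m]S_\F>0$ whenever $3^{100}n\leq m\leq n^2/20000$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{mainth} applies to all these forms, and $1\leq P_\F(m)\leq\Phi(t)$ with $t=4\pi m/n$. So (b) follows from \eqref{Hbound}.

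In (a) we have $e^{-\pi t}\sim e^{-w}/n$. The lattice $D_4^*$ has $24$ vectors with $|\xi|^2=1$, and its other nonzero vectors have $|\xi|^2\geq2$. Hence $\Phi(t)\to\exp(6e^{-w})$ in the first case. For fixed $j$, the vectors made of $j$ minimal vectors in distinct summands contribute
\[
\binom{n/4}{j}24^j\J_k(j\pi t)\longrightarrow\frac{(6e^{-w})^j}{j!}
\]
to $P_\F(m)$. As all terms are positive, this gives the matching lower bound. For $D_n^+$ we have
\[
2\Phi(t)=\Bigl(\sum_{j\in\zz}e^{-\pi tj^2}\Bigr)^n+\Bigl(\sum_{j\in\zz}(-1)^je^{-\pi tj^2}\Bigr)^n+\Bigl(\sum_{j\in\zz}e^{-\pi t(j+1/2)^2}\Bigr)^n,
\]
which tends to $2\cosh(2e^{-w})$. The lower bound comes from the vectors with $2j$ entries $\pm1$ and the others zero.

In (c), a pair $\pm\xi$ with $|\xi|^2=2$ has $X_\xi+X_\xi^2/k\leq n/200$. Thus $P_\F(m)\geq1+2e^{-n/200}$, and $(1+\varepsilon)P_\F(m)>1$.
\end{proof}

A factor $2$ remains between (a) and (b). It would disappear under the conjecture of Regev and Stephens-Davidowitz that $\zz^n$ has the largest Gaussian sum among integral lattices, see \cite{SDS}.

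Since Theorem \ref{mainth} ignores the shape of $L$, it can be applied repeatedly to orthogonal complements.

\begin{corollary}\label{corforms}
Let $\F$ be even unimodular.
\begin{enumerate}
\item[(a)] If $n$ is large, then $\F$ represents every form $m_1y_1^2+\cdots+m_gy_g^2$ with $g\leq n/(400\log n)$ and all $m_i\geq3^{202}n$.
\item[(b)] For each $g$ there is a constant $C_g$ such that, if $n\geq C_g$, then $\F$ represents every positive definite form $\G=\sum_{a,b=1}^g g_{ab}y_ay_b$ with $g_{ab}=g_{ba}\in\zz$ and minimum at least $C_gn$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $m_1\leq\cdots\leq m_g$, and suppose that orthogonal vectors $v_1,\ldots,v_{j-1}$ with $\F(v_i)=m_i$ have been found. Their orthogonal complement has the same discriminant group as the primitive lattice that they span. This group has order at most $(2m_j)^g$ and needs fewer than $g$ generators. Hence the complement satisfies the rank condition, and its root determinant $\Delta'$ satisfies
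\[
n(3\Delta')^{100}\leq3^{100}n(2m_j)^{1/(2\log n)}\leq3^{100}n(2em_j/n)^{1/2}\leq m_j.
\]
Theorem \ref{mainth} now provides $v_j$.

(b) Take $\G$ Minkowski reduced, so that $\G(y)\gg_g\min(\G)\sum y_a^2$, and put $R=3^{202}n$. Choose
\[
\G_0=\sum_am_{aa}y_a^2+\sum_{a<b}m_{ab}(y_a+y_b)^2,\qquad R\leq m_{ab}<2R,
\]
whose matrix is congruent to $(g_{ab})$ modulo $R$. If $C_g$ is large, $(\G-\G_0)/R$ is positive definite with an integer matrix and a large minimum. By Hsia, Kitaoka and Kneser \cite{HKK}, such a form is a sum of $2g+3$ squares of integral linear forms, there being no local obstruction. So $\G$ is represented by a diagonal form in $O(g^2)$ variables with all coefficients at least $R$, and (a) applies.
\end{proof}

\begin{remark}\label{sharp}
For even unimodular forms, \eqref{siegel} and Stirling's formula give $\sum_{1\leq m\leq n/40}[m]E_\F\to0$. So for large $n$ some class represents no positive integer up to $n/40$. This is the Conway--Thompson argument \cite[Chapter II, \S9]{MH}, and it shows that the factor $n$ in Theorems \ref{mainth} and \ref{tartth} and in Corollary \ref{corforms} is needed.

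Next let $\F=2\F_0+ax_n^2$, where $\F_0$ is a sum of copies of $E_8$ in a basis of roots and $a\geq3$ is odd. Then $D=2^na$ and $\mu=a$, and $a-2$ is locally represented but not represented. Letting $a\to\infty$ shows that the exponent of $D$ in Theorem \ref{tartth}(a) cannot be lowered. Taking $a=2^n-1$, so that $\Delta\leq4$, shows the same for $\mu$ in Theorem \ref{tartth}(b).
\end{remark}

\section{Gaussian sums over the dual lattice}\label{sec_gauss}

For a subset $Y$ of $L\otimes\rr$ put $\rho_s(Y)=\sum_{y\in Y}e^{-\pi s|y|^2}$. Poisson summation gives
\begin{equation}\label{poisson}
\Phi(s)=(\Delta/s)^k\rho_{1/s}(L).
\end{equation}
It also shows that $\rho_s(y+\Lambda)\leq\rho_s(\Lambda)$ for every lattice $\Lambda$ and every $y$.

The count in the next proof is the polynomial method of \cite{DGS}, applied to integral lattices as in \cite{RSint}.

\begin{lemma}\label{count}
We have $\Phi(1/2)\leq(3\Delta)^k$, and \eqref{Hbound} holds.
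\end{lemma}

\begin{proof}
In an even lattice of rank $n$, attach to each vector $x$ with $|x|^2=2j$ the polynomial $y\mapsto\prod_{i=-2j}^{2j-1}(\ip xy-i)$. It is nonzero at $x$ and vanishes at every other lattice vector of the same length. These polynomials are therefore linearly independent, so there are at most $\binom{n+4j}{4j}\leq(n+1)^{4j}$ such vectors.

Applied to $\sqrt NL^*$ this gives \eqref{Hbound}. Applied to $L$ it gives
\[
\rho_2(L)\leq\sum_{i\geq0}\binom{n+i}{i}e^{-\pi i}=(1-e^{-\pi})^{-n-1}\leq(3/2)^k,
\]
and \eqref{poisson} finishes the proof.
\end{proof}

\begin{lemma}\label{slow}
If $t\geq(3\Delta)^{100}$ and $1\leq K\leq2t$, then $\Phi(t/K)\leq(2K)^{k/100}\Phi(t)$.
\end{lemma}

\begin{proof}
We use the duplication formula for theta functions, in the manner of \cite{RSineq}. The map $(x,y)\mapsto(x+y,x-y)$ is a bijection from $L^*\times L^*$ onto the pairs that are congruent modulo $2L^*$. Hence
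\begin{equation}\label{convex}
\Phi(s)^2=\sum_{Y\in L^*/2L^*}\rho_{s/2}(Y)^2\leq\rho_{s/2}(2L^*)\rho_{s/2}(L^*)=\Phi(2s)\Phi(s/2).
\end{equation}
So the non-negative sequence $\varphi_j=\log\Phi(t/2^j)$ is convex.

Let $J=\lfloor\log_22t\rfloor$. Then $J\geq100\log_2(3\Delta)$, and $\varphi_J\leq k\log(3\Delta)$ by Lemma \ref{count}. For $0\leq j\leq J$, convexity gives
\[
\varphi_j-\varphi_0\leq\frac jJ\,\varphi_J\leq\frac{jk\log2}{100}.
\]
If $K\leq2^J$, take $j=\lceil\log_2K\rceil$. If $K>2^J$, then $K>t$, and $\Phi(t/K)\leq\Phi(1/2)\leq t^{k/100}\leq K^{k/100}$.
\end{proof}

\section{Expansions of theta series at the cusps}\label{sec_cusp}

For a reduced fraction $a/c$ with $c\geq1$ and for $\xi\in c^{-1}L^*$, let
\[
G(a/c,\xi)=c^{-n}\sum_{x\in L/cL}e\Bigl(\frac{a\F(x)}c+\ip x\xi\Bigr).
\]
Up to normalization, $G(a/c,0)$ is the constant term of $\theta_\F$ at the cusp $a/c$. The singular series has the standard expansion
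\begin{equation}\label{sing}
\Sing(m)=\sum_{c\geq1}\ \sum_{\substack{a\bmod c\\ \gcd(a,c)=1}}G(a/c,0)\,e(-am/c),
\end{equation}
and $\beta_p(m)$ is the same sum restricted to powers of $p$, see \cite[Chapter 11]{iwaniec}.

\begin{lemma}\label{gauss}
We have $|G(a/c,\xi)|\leq\gamma(c)$, where
\[
\gamma(c)=\prod_{i=1}^n\Bigl(\frac{\gcd(c,d_i)}c\Bigr)^{1/2}\leq\min\{1,(\Delta/c)^k\}.
\]
\end{lemma}

\begin{proof}
Write $|G|^2$ as a sum over pairs $(x+h,x)$. The sum over $x$ vanishes unless $\ip hL\subseteq c\zz$, and this holds for exactly $\prod_i\gcd(c,d_i)$ classes $h\in L/cL$. The last inequality follows from $\prod d_i=D$.
\end{proof}

Fix $m\geq n$ and put
\[
t=\frac{4\pi m}n,\qquad \kappa=\frac{e^k\Gamma(k)}{2\pi k^{k-1}},\qquad W(u)=\kappa\,(1-iu)^{-k}e^{-iku}.
\]
Stirling's formula gives $\kappa\leq\sqrt k$. Since $(1+u^2)^{k/2}\geq1+ku^2/2$, it follows that
\begin{equation}\label{Wint}
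\int_\rr|W(u)|\,du\leq5.
\end{equation}
Define
\[
F_{a/c}(u)=e(-am/c)\,W(u)\sum_{\xi\in c^{-1}L^*}G(a/c,\xi)\exp\Bigl(-\frac{\pi t|\xi|^2}{1-iu}\Bigr).
\]
With $v=c\sqrt{1+u^2}$, Lemma \ref{gauss} gives
\begin{equation}\label{Fbound}
|F_{a/c}(u)|\leq\kappa\,(1+u^2)^{-k/2}\gamma(c)\,\Phi(t/v^2).
\end{equation}

\begin{lemma}\label{farey}
There are intervals $U_{a/c}$ containing $[-\sqrt t/(2c),\sqrt t/(2c)]$, on which $v^2\leq2t$, such that
\[
\frac{[m]\theta_\F}{M(m)}=\sum_{c\leq\sqrt t}\ \sum_{\substack{a\bmod c\\ \gcd(a,c)=1}}\int_{U_{a/c}}F_{a/c}(u)\,du.
\]
\end{lemma}

\begin{proof}
Integrate $\theta_\F(z)e(-mz)$ over a period on the line $\operatorname{Im}z=1/t$, using the Farey dissection of order $\lfloor\sqrt t\rfloor$. On the arc of $a/c$ write $z=a/c+(u+i)/t$. The endpoints of the arc satisfy $\sqrt t/(2c)\leq|u|\leq\sqrt t/c$, which gives the assertions on $U_{a/c}$. Poisson summation over the cosets of $cL$ gives
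\[
\theta_\F(z)=\frac{t^k}{\sqrt D}(1-iu)^{-k}\sum_{\xi\in c^{-1}L^*}G(a/c,\xi)\exp\Bigl(-\frac{\pi t|\xi|^2}{1-iu}\Bigr).
\]
Finally $e(-mz)=e(-am/c)e^{k-iku}$, $dz=du/t$, and $e^kt^{k-1}/\sqrt D=\kappa M(m)$.
\end{proof}

\begin{lemma}\label{bessel}
For $X\geq0$ we have $\int_\rr W(u)e^{-X/(1-iu)}\,du=\J_k(X)$. If $k\geq10$ and $0\leq X\leq k/10$, then
\[
e^{-X-X^2/k}\leq\J_k(X)\leq e^{-X}.
\]
\end{lemma}

\begin{proof}
Fourier inversion for the gamma distribution gives
\[
\int_\rr(1-iu)^{-\nu}e^{-iku}\,du=\frac{2\pi k^{\nu-1}e^{-k}}{\Gamma(\nu)}\qquad(\nu>1).
\]
Expanding $e^{-X/(1-iu)}$ and integrating termwise proves the first claim.

The positive zeros of $J_{k-1}$ exceed $k-1$, and the product formula \cite[\S\S15.3, 15.41]{bessel} gives
\[
\J_k(X)=\prod_{j\geq1}(1-X/z_j),\qquad z_j>\frac{(k-1)^2}{4k}.
\]
Comparison with the power series yields $\sum z_j^{-1}=1$ and $\sum z_j^{-2}=1/(k+1)$. In the stated range $X/z_j\leq1/2$. It remains to use $-x-x^2\leq\log(1-x)\leq-x$ for $0\leq x\leq1/2$.
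\end{proof}

We also need a lower bound for $\Sing(m)$. For fixed $n$ sharper ones are known \cite{BD,waibel}. We give a short proof in which the uniformity in $n$ is evident. Here and in Section \ref{sec_tart} we use the fact that a quadratic form, degenerate or not, on a $\zz_p$-lattice of rank at least $5$ has a primitive zero.

\begin{lemma}\label{local}
If $n\geq8$ and $m$ is locally represented, then $\Sing(m)\geq\frac12\Delta^{-48}$.
\end{lemma}

\begin{proof}
If $p\nmid d_6$, then $\gamma(p^j)\leq p^{-3j}$, so $\beta_p(m)\geq1-1/(p(p+1))$. The product of these factors is at least $1/2$.

Now let $\nu=v_p(d_6)\geq1$, put $\ell=2\nu+1$, and take $x_0\in L_p=L\otimes\zz_p$ with $\F(x_0)=m$. Choose a basis $b_i$ of $L$ such that the vectors $b_i/d_i$ form a basis of $L^*$. The $\zz_p$-span of $b_1,\ldots,b_6$ contains a primitive vector $f$ with $\F(f)=\ip f{x_0}=0$. Since $f\notin p^{\nu+1}L_p^*$, one of $x_0$ and $x_0+f$ lies outside $p^{\nu+1}L_p^*$. Call it $x_1$. Then $\F(x_1)=m$, and there is $w\in L_p$ with $v_p(\ip{x_1}w)=\nu$.

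Let $Z$ be the set of $y\in L_p$ with
\[
\F(y)\equiv\ip y{x_1}\equiv\ip yw\equiv0\pmod{p^\ell}.
\]
For any $y_1,\ldots,y_7\in L_p$ there is a primitive $(c_i)\in\zz_p^7$ with $\sum c_iy_i\in Z$, since the two linear conditions leave a primitive sublattice of rank at least $5$. Only the residues of the $c_i$ modulo $p^\ell$ matter. For fixed primitive $(c_i)$ and independent uniform $y_i$, the sum $\sum c_iy_i$ is uniform in $L_p$. Hence $\operatorname{vol}Z\geq p^{-7\ell}$.

The set
\[
Y=\{x\in L_p:\ \F(x)\equiv m\bmod p^\ell,\ \ v_p(\ip xw)=\nu\}
\]
contains $x_1+Z$ and is invariant under translation by $p^{\nu+1}\zz_pw$. For $x\in Y$ we have
\[
\F(x+p^{\nu+1}\lambda w)=\F(x)+p^\ell\bigl(\epsilon\lambda+p\F(w)\lambda^2\bigr)
\]
with $\epsilon$ a unit. The bracket is an isometry of $\zz_p$ onto itself as a function of $\lambda$. So $\F$ is equidistributed in $m+p^\ell\zz_p$ on $Y$, and
\[
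\beta_p(m)\geq p^\ell\operatorname{vol}Y\geq p^{-6\ell}\geq p^{-18\nu}.
\]
Therefore $\Sing(m)\geq\frac12d_6^{-18}$, and $d_6\leq D^{1/(n-5)}\leq\Delta^{8/3}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec_main}

Let $n$ be large. We have $t\geq(3\Delta)^{100}$ and $X_\xi=\pi t|\xi|^2$. The rank condition means that $d_i=1$ for $i\leq\lceil n/5\rceil$, so $\gamma(c)\leq c^{-k/5}$. By \eqref{sing},
\begin{equation}\label{singone}
\Sing(m)=1+O(2^{-k/5}).
\end{equation}
By \eqref{Fbound} and Lemma \ref{slow}, for $u\in U_{a/c}$ we have
\[
|F_{a/c}(u)|\leq\sqrt k\;2^{k/100}c^{-0.18k}(1+u^2)^{-0.49k}\,\Phi(t).
\]
In Lemma \ref{farey}, the cusps with $c\geq2$ and the part $|u|>1$ of $U_{0/1}$ therefore contribute $O(\sqrt k\,2^{-0.17k}\Phi(t))$. Since $G(0/1,\xi)=1$, we obtain
\begin{equation}\label{onecusp}
\frac{[m]\theta_\F}{M(m)}=\sum_{\xi\in L^*}\int_{-1}^1W(u)e^{-X_\xi/(1-iu)}\,du+O\bigl(\sqrt k\,2^{-0.17k}\Phi(t)\bigr).
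\end{equation}

We first discard the vectors with $X_\xi>k/10$. Put $w=1+u^2\in[1,2]$. The function $w^{-k/2}e^{-k/(20w)}$ is decreasing for $w\geq1$, so Lemma \ref{slow} gives
\[
w^{-k/2}\sum_{X_\xi>k/10}e^{-X_\xi/w}\leq w^{-k/2}e^{-k/(20w)}\,\Phi\Bigl(\frac t{2w}\Bigr)\leq e^{-k/20}8^{k/100}\Phi(t).
\]
There are at most $e^{k/10}\Phi(t)$ vectors with $X_\xi\leq k/10$. For each of them we extend the integral in \eqref{onecusp} to $\rr$, at a cost of $O(\sqrt k\,2^{-k/2})$. By Lemma \ref{bessel},
\begin{equation}\label{almost}
\frac{[m]\theta_\F}{M(m)}=P_\F(m)+O\bigl(\sqrt k\,e^{-k/20}8^{k/100}\Phi(t)\bigr).
\end{equation}

It remains to compare $P_\F(m)$ with $\Phi(t)$. Lemma \ref{bessel} gives the stated bounds for the terms of $P_\F(m)$. Together with Lemma \ref{slow}, applied to $2t$ with $K=2$, they give
\[
P_\F(m)\geq\sum_{X_\xi\leq k/10}e^{-2X_\xi}\geq\Phi(2t)-e^{-k/10}\Phi(t)\geq\tfrac12\,4^{-k/100}\Phi(t).
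\]
The relative error in \eqref{almost} is thus
\[
O\bigl(\sqrt k\,e^{-k/20}32^{k/100}\bigr)=O\bigl(\sqrt k\,e^{-0.015k}\bigr).
\]
By \eqref{siegel} and \eqref{singone} we may replace $M(m)$ by $[m]E_\F$, and the total relative error is at most $e^{-k/100}=e^{-n/200}$ when $n$ is large. \qed

\section{Proof of Theorem \ref{tartth}}\label{sec_tart}

For bounded $n$ both parts follow from \eqref{wat}, since $D=\Delta^n$. So let $n>\max\{n_0,1008\}$. Choose a basis $b_1,\ldots,b_n$ of $L$ that minimizes $\mu_0=\max_i\F(b_i)$, so that $\mu_0\leq\mu$. We show that a locally represented $m$ is represented whenever
\begin{equation}\label{goal}
m\geq\min\{D,25\Delta^{10}\mu_0\}+6^{100}\Delta^{504}n.
\end{equation}
This gives (b) at once. It also gives (a), because $nD^{504/n}\ll n$ if $D\leq n^2$, and $nD^{504/n}\leq n\sqrt D\leq D$ otherwise.

As in the arithmetic proofs of Tartakowsky's theorem \cite{HI,HKK}, we meet the local conditions with one vector and represent the remainder in its orthogonal complement. Put $h=\lceil n/2\rceil$ and $d=d_h$. Then $d^{n/2}\leq D$, so $d\leq\Delta^2$. If $d=1$, Theorem \ref{mainth} applies directly. Assume $d\geq2$.

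\medskip
{\bf Step 1: A bound for $\mu_0$.} Take a Korkine--Zolotarev basis of $L$, with Gram--Schmidt vectors $u_1,\ldots,u_n$. The vector $u_i$ is a shortest vector in a projection of $L$ of rank $j=n-i+1$. The determinant of this projection is $D$ divided by a principal minor of order $i-1$ of the Gram matrix. That minor is a positive multiple of $d_1\cdots d_{i-1}$.

For $j\geq2$, Minkowski's theorem gives $|u_i|^2\leq n\sqrt D\leq nDd^{-n/4}$. For $j=1$ we have $|u_n|^2\leq Dd^{-(n-h)}\leq Dd^{-n/4}$. Each basis vector has squared length at most $\sum_i|u_i|^2$. Hence
\begin{equation}\label{mu}
\mu_0\leq n^2Dd^{-n/4}.
\end{equation}

\medskip
{\bf Step 2: A sublattice of large rank modulo every prime.} Let $p\mid d$ and $\nu=v_p(d)$. Take a Jordan splitting $L_p=\perp_{j\geq0}K_j$, where $K_j$ is zero or $p^j$-modular. The components with $j\leq\nu$ have total rank at least $n/2$. So we can choose $a_p\in\{\nu,\nu+1\}$ such that those with $j\leq\nu$ and $j\equiv a_p\pmod2$ have total rank at least $n/4$.

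Let $L'$ be the lattice with
\[
L'_p=\perp_{j\geq0}\,p^{\max\{0,\lceil(a_p-j)/2\rceil\}}K_j\quad(p\mid d),\qquad L'_p=L_p\quad(p\nmid d),
\]
and put $\sigma=\prod_{p\mid d}p^{a_p}$. Then $dL\subseteq L'\subseteq L$ and $d\leq\sigma\leq d^2$. The bilinear form $\sigma^{-1}\ip{\cdot}{\cdot}$ is integral on $L'$, and it has rank at least $n/4$ modulo every prime.

Let $L''$ be the even sublattice of $L'$ for this form. It has index at most $2$, and $\F/\sigma$ takes integer values on it. Its determinant for the scaled form is at most
\begin{equation}\label{det}
4d^{2n}D\sigma^{-n}\leq4d^nD\leq4\Delta^{3n}.
\end{equation}

\medskip
{\bf Step 3: A short solution modulo $\sigma$.} For each $p\mid d$ choose $x\in L_p$ with $\F(x)=m$ and with as few nonzero coordinates as possible in the basis $b_i$. There are at most five. Otherwise the span of six of the corresponding $b_i$ contains a primitive $f$ with $\F(f)=\ip fx=0$. Adding a suitable multiple of $f$ to $x$ would then remove a coordinate without changing $\F(x)$.

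The number of primes dividing $d$ is at most $\sqrt d$. By the Chinese remainder theorem there is a nonzero $x_0\in L$ with $\F(x_0)\equiv m\pmod\sigma$ that has at most $5\sqrt d$ nonzero coordinates, all in $[1,\sigma]$. By the triangle inequality and \eqref{mu},
\begin{equation}\label{xzero}
\F(x_0)\leq25d\sigma^2\mu_0\leq25d^5\mu_0\leq\min\{D,25\Delta^{10}\mu_0\}.
\end{equation}
Here we used $25n^2d^{5-n/4}\leq1$, which holds as $d\geq2$ and $n>1008$.

\medskip
{\bf Step 4: The orthogonal complement.} Let $L_1=\{y\in L'':\ip y{x_0}=0\}$, with the quadratic form $\F/\sigma$. It has rank $n-1$. Its image in $L'/pL'$ has codimension at most $2$. So its bilinear form has rank at least $n/4-4\geq n/5$ modulo every $p$.

For the scaled form, $\sigma x_0$ lies in the dual of $L''$ and has squared length $2\sigma\F(x_0)$. The determinant of $L_1$ is that of $L''$ multiplied by the squared length of the primitive dual vector in this direction. By \eqref{det} and \eqref{xzero} it is at most
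\[
8\Delta^{3n}\sigma D\leq8\Delta^{4n+4}\leq(2\Delta^5)^{n-1}.
\]
By \eqref{goal}, \eqref{xzero} and $\sigma\leq\Delta^4$, the integer $m_1=(m-\F(x_0))/\sigma$ is at least $n(6\Delta^5)^{100}$. Theorem \ref{mainth} gives $y\in L_1$ with $\F(y)=\sigma m_1$. Then $\F(x_0+y)=m$. \qed

\section{Proof of Theorem \ref{asyth}}\label{sec_asy}

(a) By \eqref{poisson} we have $(\Delta/s)^k\leq\Phi(s)\leq3/2$, so $s\geq1/2$. Put $V=T^{1/4}$. Since $t=4\pi Ts$, we have $V\leq\sqrt t/2$. Hence every pair $(a/c,u)$ with $v=c\sqrt{1+u^2}\leq V$ occurs in Lemma \ref{farey}.

Let $F^0_{a/c}(u)$ be the term $\xi=0$ of $F_{a/c}(u)$. By \eqref{sing} and Lemma \ref{bessel} with $X=0$,
\[
\Sing(m)=\sum_{c\geq1}\ \sum_{\substack{a\bmod c\\ \gcd(a,c)=1}}\int_\rr F^0_{a/c}(u)\,du.
\]
We compare this with Lemma \ref{farey}.

For $v\leq V$ we have $|F_{a/c}(u)-F^0_{a/c}(u)|\leq|W(u)|H(t/V^2)$. At most $V^2$ cusps occur, so by \eqref{Wint} this range contributes at most $5V^2H(t/V^2)$ to the difference.

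For $v>V$, Lemmas \ref{count} and \ref{gauss} and \eqref{Fbound} bound $F_{a/c}$ on $U_{a/c}$, and $F^0_{a/c}$ on $\rr$, by
\[
\sqrt k\,(3\Delta^2/v)^k\leq\sqrt k\,(3\Delta^2)^kV^{3-k}v^{-3}.
\]
Also $\sum_{c\geq1}c\int_\rr v^{-3}\,du=\pi^2/3$. Therefore
\[
\Bigl|\frac{[m]\theta_\F}{M(m)}-\Sing(m)\Bigr|\leq5V^2H(t/V^2)+7\sqrt k\,(3\Delta^2)^kV^{3-k}.
\]

For $K\geq1$ we have $H(Ks)\leq H(s)^K$, so $H(t/V^2)\leq2^{-11\sqrt T}H(s)^{\sqrt T}$. As $k\geq4$, we also have $V^{3-k}\leq T^{-k/16}$. Dividing by $\Sing(m)$ and using Lemma \ref{local}, we obtain
\[
\frac{|[m]S_\F|}{[m]E_\F}\leq10\Delta^{48}\sqrt T\,2^{-11\sqrt T}H(s)^{\sqrt T}+(3\Delta)^{14k}T^{-k/16}.
\]
Since $T\geq(3\Delta)^{500}$, this is at most $H(s)^{\sqrt T}+T^{-k/32}$, as required.

\medskip
(b) We evaluate $\theta_\F$ and $E_\F$ at $z=i/\eta$. Put $R=(\eta/\Delta)^k$. By \eqref{poisson}, $\theta_\F(i/\eta)=\frac32R$. By \eqref{poisson} and Lemma \ref{slow}, the terms with $m<n\eta/30$ contribute at most
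\[
e^{2\pi k/15}\theta_\F(2i/\eta)=e^{2\pi k/15}2^{-k}R\,\Phi(\eta/2)\leq\tfrac32R\,e^{2\pi k/15}2^{-0.98k}\leq0.1R,
\]
because $k\geq12$. Hence
\begin{equation}\label{thetabig}
\sum_{m\geq n\eta/30}[m]\theta_\F\;e^{-2\pi m/\eta}\geq1.4R.
\end{equation}

On the other hand, \eqref{siegel}, \eqref{sing} and the Lipschitz summation formula give
\[
\sum_{m\geq1}[m]E_\F\;e^{-2\pi m/\eta}=R\sum_{a/c\in\qq}G(a/c,0)\,(1+i\eta a/c)^{-k}.
\]
The term $a=0$ of the last sum is $1$. By Lemma \ref{gauss}, the others add up in absolute value to at most
\[
\Delta^k\sum_{c\geq1}\sum_{a\neq0}(c^2+a^2\eta^2)^{-k/2}\leq\Delta^k\eta^{3-k}\sum_{c\geq1}\sum_{a\neq0}(c^2+a^2)^{-3/2}\leq4\Delta^k\eta^{3-k}\leq0.1.
\]
So $\sum_{m\geq1}[m]E_\F\,e^{-2\pi m/\eta}\leq1.1R$. The coefficients of $E_\F$ are non-negative and $1.4>\frac54\cdot1.1$. Thus \eqref{thetabig} forces $[m]\theta_\F>\frac54[m]E_\F$ for some $m\geq n\eta/30$. \qed

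\end{document}
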